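# The Li–Yau heat kernel bound under non-negative Ollivier curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Li–Yau Gaussian upper bound, with the sharp constant in the exponent, on every bounded-degree graph of non-negative Ollivier–Ricci curvature. No dimension or doubling hypothesis is needed. We also prove a Harnack inequality, an optimal $L^2$ gradient estimate, and that the random walk has diffusive fluctuations. These results hold for all uniformly elliptic weights. In that generality the other half of the Li–Yau theory is false: we construct non-negatively curved weighted graphs of uniformly bounded geometry with no uniform volume doubling or Gaussian lower bound.

## 1. Introduction

Cushing, Kamtue, Koolen, Liu, Münch and Peyerimhoff [6] studied how far Riemannian comparison geometry extends to Ollivier curvature. Their version of Cheng's theorem in positive curvature has recently been completed [24]. In non-negative curvature the central Riemannian results are the Bishop–Gromov inequality and the Li–Yau heat kernel estimates [12]. Ollivier asked for an analogue of the former [16, Problem L]. This paper concerns both.

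### Setting

Let $G$ be a connected graph, finite or infinite, with graph distance $d$. Let $P$ be a Markov kernel on its vertices such that, for some $p\in(0,1/2]$:

- **(H1)** $P(x,x)\ge 1/2$, $\;P(x,y)\ge p$ if $x\sim y$, and $P(x,y)=0$ if $d(x,y)>1$.
- **(H2)** $W_1(P(x,\cdot),P(y,\cdot))\le d(x,y)$ for all $x,y$.

Condition (H2) is non-negative Ollivier curvature [15], and it suffices to check it on edges. The main example is the lazy simple random walk on a graph of maximum degree $D$ and non-negative Lin–Lu–Yau curvature, with $p=1/(2D)$; see [2].

Write $(X_t)$ for the chain. When $P$ is reversible with respect to a measure $m$, put
$$h_t(x,y)=P^t(x,y)/m(y),\qquad V(x,r)=m(B(x,r)).$$
Times are positive integers. Constants $c,C>0$ depend only on $p$ and on the parameters $\varepsilon,q,M$ where these occur.

### Previous results

- Total variation decays as $\|P^t(x,\cdot)-P^t(y,\cdot)\|_{TV}\le Cd(x,y)/\sqrt t$ (Münch [13], Münch–Salez [14]).
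- Hutchcroft and Münch [11] proved averaged subexponential growth. They conjectured that unweighted graphs have polynomial growth and satisfy $\mathbb E_x d(x,X_t)^2\le Ct$. The transitive case is proved in [3]. Polynomial growth in general was proved in December 2026 [21, 23]. It gives $\mathbb E_x d(x,X_t)^2\le Ct\log(2t)$.
- Zhou [18] proved, in continuous time, a log-Harnack inequality: the relative entropy between walks started at distance $d$ is at most $C(d^2/t+d/\sqrt t)$. Zhou deduced that the entropy of the walk is at least $\log V(x,\sqrt t)-C$, and that diffusivity implies doubling.
- Doubling and Poincaré inequalities, and hence Gaussian bounds, are known under Bakry–Émery-type conditions [10, 19]. These are different from (H2).

To my knowledge, no pointwise Gaussian bound with the correct volume factor was known under (H2). The preprints [20, 22] treat neighbouring questions. I could not consult the full texts of [19–24].

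### New results

**Theorem 1 (Li–Yau upper bound).** *Assume (H1), (H2) and reversibility. For every $\varepsilon>0$ and all $x,y,t$,*
$$h_t(x,y)\le \frac{C}{\sqrt{V(x,\sqrt t)\,V(y,\sqrt t)}}\exp\Big(-\frac{d(x,y)^2}{(1+\varepsilon)t}\Big).$$

The lazy walk on $\mathbb Z$ shows that $1+\varepsilon$ cannot be replaced by a number below $1$.

The next two theorems do not need reversibility. The first is a discrete form of Wang's Harnack inequality [17].

**Theorem 2 (Harnack inequality).** *Assume (H1) and (H2). For every $q>1$, every $f\ge0$ and every integer $r\ge d(x,y)$,*
$$(P^tf(x))^q\le Ce^{Cr^2/t}\,P^{t+r}(f^q)(y).$$

**Theorem 3 (gradient estimate and diffusive fluctuations).** *Assume (H1) and (H2).*

*(a) For $x\sim y$,*
$$\sum_z\frac{(P^t(x,z)-P^t(y,z))^2}{P^t(x,z)+P^t(y,z)}\le\frac Ct .$$

*(b) For all $x,t$ there is a vertex $z$ with $\mathbb P_x(d(X_t,z)\ge\lambda\sqrt t)\le Ce^{-\lambda^2/4}$ for all $\lambda\ge0$.*

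In (a), the estimates of [13, 14, 18] give only the rate $t^{-1/2}$. The rate $t^{-1}$ is attained on $\mathbb Z$, and it is strong enough to imply the polynomial growth theorem.

**Corollary 4.** *Assume (H1), (H2) and reversibility.*

*(a) The walk is transient if and only if $\sum_{r\ge1} r/V(x,r)<\infty$.*

*(b) If $1\le m\le M$, then $V(x,r)\le Cr^C$ for $r\geq 1$, and $\mathbb E_xd(x,X_t)^2\le Ct\log(2t)$.*

*(c) The following are equivalent, each being required uniformly in the vertices and the scale. The constant $K$ in each is controlled by $p$ and the constant in any other.*

1. $V(x,2r)\le KV(x,r)$.
2. $\mathbb E_xd(x,X_t)^2\le Kt$.
3. $h_t(x,y)\ge 1/(KV(x,\sqrt t))$ *whenever* $d(x,y)\le\sqrt t/K$.

Part (a) is the analogue of Varopoulos's criterion for manifolds. Part (b) gives an independent proof of polynomial growth.

The conditions in (c) fail trivially for the biased walk on $\mathbb Z$, whose measure grows exponentially. We show that they can fail even when $m$ is within a factor $2$ of counting measure.

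**Theorem 5 (failure of Bishop–Gromov).** *There are absolute constants $p,c>0$ and finite graphs $G_n$ of maximum degree $8$ with the following properties. Each carries a kernel satisfying (H1) and (H2), reversible for a measure with values in $\{1/2,1\}$. For some vertices $o_n$ and some $r_n,t_n\to\infty$,*
$$V(o_n,2r_n)\ge r_n^{\,c}\,V(o_n,r_n),\qquad \mathbb E_{o_n}d(o_n,X_{t_n})\ge c\sqrt{t_n\log t_n}.$$

So the logarithm in Corollary 4(b) is necessary, and Theorem 1 has no uniform matching lower bound.

I do not settle the diffusive part of the Hutchcroft–Münch conjecture for unweighted graphs. Theorem 3(b) reduces it to bounding $d(x,z)$. Theorem 5 shows that a proof must use more than upper and lower bounds on the weights.

An independent appendix disproves the Bakry–Émery conjecture of [6].

## 2. Two known lemmas

Assume (H1) and (H2) in Sections 2–6. Write $\mathrm{KL}$ for relative entropy.

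**Lemma 6** ([13, 14]). $\|P^t(x,\cdot)-P^t(y,\cdot)\|_{TV}\le Cd(x,y)/\sqrt t$.

*Proof.* Let $d=d(x,y)\ge1$, and let $x'$ be a neighbour of $x$ closer to $y$. Suppose an optimal one-step coupling changes the distance with probability less than $p/2$. Then it gives mass at least $p/2$ to pairs $(x',b)$ at distance $d$, and mass at least $p/2$ to pairs $(a,y)$ at distance $d$. Exchanging partners on mass $p/2$ produces pairs $(x',y)$ and $(a,b)$, at distances $d-1$ and at most $d+1$. Hence some optimal coupling changes the distance with probability at least $p/2$.

Iterate these couplings from two neighbours. The distance $D_k$ is a supermartingale, absorbed at $0$, with increments of size at most $2$. Put $\lambda=t^{-1/2}$, $\psi(s)=1-e^{-\lambda s}$ and $b_k=\mathbb E[e^{-\lambda D_k};D_k>0]$. Taylor's formula gives $\mathbb E\psi(D_{k+1})\le\mathbb E\psi(D_k)-c\lambda^2b_k$, so $\sum_kb_k\le C/\lambda$. For $k<t$,
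$$\mathbb P(D_t>0)\le \mathbb P(D_k>0)=\mathbb E\psi(D_k)+b_k\le\lambda+b_k .$$
Average over $k<t$. The triangle inequality handles general $x,y$. ∎

**Lemma 7** (cf. [8, 15]). *Let $\mu=P^t(x,\cdot)$ and let $F$ be $1$-Lipschitz. For every $\rho\geq 0$ and every probability measure $\nu$,*
$$\mu(F\ge\mu F+\rho)\le e^{-\rho^2/2t},\qquad |\nu F-\mu F|\le\sqrt{2t\,\mathrm{KL}(\nu\|\mu)}.$$
*If $\mu(B)\ge1/2$, then $\mu(d(\cdot,B)\ge\rho)\le2e^{-\rho^2/4t}$.*

*Proof.* By (H2), every $P^kF$ is $1$-Lipschitz. So each increment of the martingale $P^{t-k}F(X_k)$ lies, conditionally on the past, in an interval of length $2$. Hoeffding's lemma gives $\mu(e^{\lambda(F-\mu F)})\le e^{\lambda^2t/2}$ for all real $\lambda$. The first two claims follow by Markov's inequality and the variational formula for entropy. For the third, apply the second with $F=d(\cdot,B)$, taking for $\nu$ the measure $\mu$ conditioned on $B$ and then on $\{F\ge\rho\}$. ∎

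## 3. The Harnack inequality

The key step compares probabilities of rare events with an exponent arbitrarily close to $1$.

**Proposition 8.** *For $\varepsilon\in(0,1)$ there are $c_0,C>0$ with the following property. If $0\le f\le1$, $P^tf(x)=e^{-L}$ and $L+d(x,y)^2/t\le c_0t$, then*
$$P^tf(y)\ge\exp\big(-(1+\varepsilon)L-C-Cd(x,y)^2/t\big).$$

We bias the walk from $x$ by $f(X_t)$, at entropy cost at most $L$, and steer a walk from $y$ until it meets the first. Coupling by change of measure comes from [1] and was used for Ollivier curvature in [18]. The entropy of the biased walk is used as in [8].

Steering over the whole time interval would cost $CL$, which is too much. Hardy's inequality finds a time horizon at which the cost is only $\varepsilon L$. This step was suggested by the reverse Hölder argument of [4] for Hamilton–Jacobi equations.

*Proof.* We may assume $d=d(x,y)\ge1$. Fix $\delta>0$ with $\log\frac1{2\delta}\ge 2048/(p\varepsilon)$. Taking $c_0\le\delta^2$ ensures $\delta t\ge1$.

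**Step 1: the biased walk.** Put $u_k=P^{t-k}f$. Let $Z$ start at $x$ and move with the kernels
$$Q_k(z,z')=P(z,z')u_{k+1}(z')/u_k(z),\qquad 0\le k<t.$$
The process $1/u_k(Z_k)$ is a positive supermartingale. Hence
$$\mathbb P\big(u_k(Z_k)\ge e^{-L}/4\text{ for all }k\le t\big)\ge3/4.\tag{1}$$
By telescoping,
$$\sum_{k<t}\mathbb E\,\mathrm{KL}\big(Q_k(Z_k,\cdot)\,\|\,P(Z_k,\cdot)\big)=\mathbb E\log\frac{f(Z_t)}{u_0(x)}\le L .$$
Let $a_k=\mathbb E\|Q_k(Z_k,\cdot)-P(Z_k,\cdot)\|_{TV}$ and $A_\tau=\sum_{k<\tau}a_k$. Pinsker's and Jensen's inequalities give $\sum_k a_k^2\le L/2$.

**Step 2: the time horizon.** By Hardy's inequality,
$$\sum_{\tau=1}^t\frac1\tau\cdot\frac{A_\tau^2}{\tau}\le4\sum_{k<t} a_k^2\le2L .$$
Since $\sum_{\delta t\le\tau\le t}1/\tau\ge\log\frac1{2\delta}$, some integer $\tau\in[\delta t,t]$ satisfies $A_\tau^2/\tau\le p\varepsilon L/1024$. Fix it, and put $\eta=8(d+2A_\tau)/\tau$. Then
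$$H:=\frac{\tau\eta^2}{p}\le\frac{128}{p}\cdot\frac{d^2+4A_\tau^2}{\tau}\le\frac{\varepsilon L}2+\frac{128\,d^2}{p\delta t}.\tag{2}$$
In particular $\eta\le1$ if $c_0$ is small enough.

**Step 3: the pursuit.** We construct a process $Y$ from $y$, jointly with $Z$. Let $T$ be their first meeting time. Suppose $k<T$ and $(Z_k,Y_k)=(z,w)$. Choose a neighbour $w'$ of $w$ closer to $z$, and couple $Q_k(z,\cdot)$ optimally with
$$R=(1-\eta)P(w,\cdot)+\eta\delta_{w'} .$$
From time $T$ on, let $Y$ move according to $P$.

Laziness gives $W_1(P(z,\cdot),\delta_{w'})\le d(z,w)-1/2$. Both $Q_k(z,\cdot)$ and $P(z,\cdot)$ are supported in $B(z,1)$. So (H2) and convexity of $W_1$ give
$$W_1(Q_k(z,\cdot),R)\le 2\|Q_k(z,\cdot)-P(z,\cdot)\|_{TV}+d(z,w)-\eta/2 .$$
Summing up to time $T\wedge\tau$ yields $0\le d+2A_\tau-\frac\eta2\mathbb E[T\wedge\tau]$. Thus $\mathbb P(T>\tau)\le1/4$. By (1), with probability at least $1/2$ the path of $Y$ belongs to
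$$\mathcal E=\{(y_0,\dots,y_\tau): u_k(y_k)\ge e^{-L}/4\text{ for some }k\le\tau\}.$$

**Step 4: removing the steering.** We have
$$\mathrm{KL}(R\|P(w,\cdot))\le\chi^2(R\|P(w,\cdot))\le\eta^2/p.$$
Given only its own past, the next step of $Y$ has a law that is a mixture of such measures $R$ and of $P(w,\cdot)$. By convexity and the chain rule, the law of $(Y_0,\dots,Y_\tau)$ has relative entropy at most $H$ with respect to the law $\mathbb P_y$ of the original chain.

Data processing gives $\frac12\log(1/\mathbb P_y(\mathcal E))\le H+\log2$, so $\mathbb P_y(\mathcal E)\ge e^{-2H}/4$. Under $\mathbb P_y$, the process $u_k(X_k)$ is a non-negative martingale. Doob's inequality therefore gives
$$P^tf(y)=u_0(y)\ge\tfrac14e^{-L}\,\mathbb P_y(\mathcal E)\ge\tfrac1{16}e^{-L-2H}.$$
Now use (2). ∎

**Proof of Theorem 2.** Choose $\varepsilon\in(0,1)$ with $1+\varepsilon<q$. Put $\mu=P^t(x,\cdot)$ and $\nu=P^{t+r}(y,\cdot)$. We claim that every set $A$ satisfies
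$$\mu(A)^{1+\varepsilon}\le K\nu(A),\qquad K=e^{C(1+r^2/t)}.\tag{3}$$
Write $\mu(A)=e^{-L}$. If $L+4r^2/t\le c_0t$, apply Proposition 8 at each $y'\in B(y,r)$ and average over $P^r(y,\cdot)$. Otherwise use $\nu(A)\ge P^r(y,x)\mu(A)\ge p^re^{-L}$ together with
$$r\log(1/p)\le\varepsilon c_0t+Cr^2/t\le\varepsilon L+C'r^2/t .$$
This proves (3).

If $\nu(f^q)=0$, then $\mu f=0$ by (3). Otherwise normalise so that $K\nu(f^q)=1$. Then $\mu(f>\lambda)\le\lambda^{-q/(1+\varepsilon)}$, and integrating over $\lambda\ge1$ gives $\mu f\le C$. ∎

## 4. The Gaussian upper bound

We pass from the Harnack inequality to the heat kernel, as is done for manifolds in [9]. Norms and inner products are those of $\ell^2(m)$.

Sum Theorem 2 with $q=2$ over $y\in B(x,r)$, against $m$. This gives $(P^tf(x))^2V(x,r)\le Ce^{Cr^2/t}\|f\|^2$. Taking $f=h_t(x,\cdot)$ yields
$$h_{2t}(x,x)\le \frac{Ce^{Cr^2/t}}{V(x,r)}\qquad\text{for all }r\ge0.\tag{4}$$

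We also use Carne's formula [5]:
$$P^s=\sum_k\mathbb P(S_s=k)\,T_{|k|}(2P-I).$$
Here $S$ is the lazy simple random walk on $\mathbb Z$, and the $T_k$ are the Chebyshev polynomials. The operator $T_k(2P-I)$ has norm at most $1$ and moves supports by at most $k$. Since $\mathbb P(|S_s|\ge\rho)\le2e^{-\rho^2/s}$, we obtain
$$\|1_AP^s1_B\|\le2e^{-d(A,B)^2/s}\,m(B)^{1/2}.\tag{5}$$

**Proof of Theorem 1.** The case $t=1$ follows from (H1), which bounds the degrees and the ratios $m(x)/m(y)$ on edges. Let $t\ge2$, $r=\lfloor\sqrt t\rfloor$ and $n\in\{\lfloor t/2\rfloor,\lceil t/2\rceil\}$. Fix $q\in(1,2)$ and put $\theta=(2-q)/q$. For $R\ge0$ let
$$B=B(x,r),\qquad A=\{z:d(x,z)\ge R\}.$$
Let $f\ge0$ be supported in $A$. Theorem 2, reversibility and Hölder's inequality give
$$m(B)(P^nf(x))^q\le C\langle P^{n+r}1_B,f^q\rangle\le C\|f\|^q\,\|1_AP^{n+r}1_B\|^{2-q}.$$
The last step uses $P^{n+r}1_B\le1$ and $2/(2-q)\ge2$. By (5) and duality,
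$$\|1_Ah_n(x,\cdot)\|\le C\,V(x,r)^{-1/2}\exp\big(-\theta(R-r)_+^2/(n+r)\big).$$
The left side vanishes if $R>n$. If $2r\le R\le n$, then $n/(n+r)\ge(R-2r)/(R-r)$. So in all cases
$$\|1_Ah_n(x,\cdot)\|\le C\,V(x,r)^{-1/2}\exp\big(-\theta(R-2r)_+^2/n\big).\tag{6}$$

Put $d=d(x,y)$, $n_1=\lfloor t/2\rfloor$ and $n_2=t-n_1$. Split the sum
$$h_t(x,y)=\sum_zh_{n_1}(x,z)h_{n_2}(y,z)m(z)$$
according to the value of $k=\min(\lfloor d(x,z)/r\rfloor,\lfloor d/r\rfloor)$. On the $k$-th part, $d(x,z)\ge kr$ and $d(y,z)\ge d-(k+1)r$. Apply Cauchy–Schwarz and (6) to each part, and use $a^2/n_1+b^2/n_2\ge(a+b)^2/t$. This gives
$$h_t(x,y)\le\frac{C(1+d/r)}{\sqrt{V(x,r)V(y,r)}}\exp\big(-\theta(d-5r)_+^2/t\big).$$
Choose $q$ so that $\theta>1/(1+\varepsilon)$. The polynomial factor and the shift by $5r$ are then absorbed into the constant. ∎

## 5. Gradient estimate and fluctuations

**Proof of Theorem 3(a).** Fix $x\sim y$. We prove by induction on $t$ that, for all $0\le f\le1$,
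$$|P^tf(x)-P^tf(y)|\le K\eta^{2/3}t^{-1/2},\qquad\eta:=P^tf(x)+P^tf(y).\tag{7}$$
We first choose a small constant $\eta_0=\eta_0(p)$, and then $K\ge1$.

If $\eta\ge\eta_0$, Lemma 6 gives (7) for large $K$. If $\eta\le t^{-3/2}$, then (7) holds because its left side is at most $\eta$. These two cases cover $t=1$.

Suppose now that $t^{-3/2}<\eta<\eta_0$. Then $t>\eta_0^{-2/3}$ is large and $L:=\log(1/\eta)\le\frac32\log t$. Put
$$\tau=\lfloor t/(16L)\rfloor\in[1,t/2],\qquad g=P^{t-\tau}f,\qquad B=\{g\le2\eta\}.$$
Markov's inequality gives $P^\tau(x,B)\ge1/2$ and $P^\tau(y,B)\ge1/2$. Let $B'=\{z:d(z,B)\le\sqrt t\}$. By Lemma 7,
$$P^\tau(x,G\setminus B')+P^\tau(y,G\setminus B')\le4e^{-t/4\tau}\le4\eta^4\le\eta^2 .$$

Let $z\in B'$ with $g(z)\ge\eta$. Proposition 8, with $\varepsilon=1/3$ and time $t-\tau$, applies to $z$ and a nearest point of $B$, because $L+2\le c_0t/2$. It gives $c\,g(z)^{4/3}\le2\eta$. Therefore $g\le C\eta^{3/4}$ on all of $B'$.

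Apply Lemma 6 to $g1_{B'}$ and the induction hypothesis to $g1_{G\setminus B'}$, both at time $\tau$. We get
$$|P^tf(x)-P^tf(y)|\le\frac{C\eta^{3/4}+K\eta^{4/3}}{\sqrt\tau}\le\frac{K\eta^{2/3}}{\sqrt t}\cdot C'\eta^{1/12}\sqrt{\log(1/\eta)} .$$
The constant $C'$ does not depend on $K$ or $\eta_0$. A small $\eta_0$ therefore closes the induction.

Now write $\mu=P^t(x,\cdot)$, $\nu=P^t(y,\cdot)$ and $\phi=(\mu-\nu)/(\mu+\nu)$. Applying (7) to the indicators of $\{\phi>\lambda\}$ and $\{\phi<-\lambda\}$ gives
$$(\mu+\nu)(|\phi|>\lambda)\le2\min\{1,(K/(\lambda\sqrt t))^3\}.$$
Integrating against $2\lambda\,d\lambda$ yields $(\mu+\nu)(\phi^2)\le6K^2/t$. ∎

**Proof of Theorem 3(b).** Fix $n\ge1$ and a vertex $z$. Put $\mu_w=P^n(w,\cdot)$ and $\bar\mu=\sum_wP(z,w)\mu_w=P^{n+1}(z,\cdot)$. For $w\sim z$ we have $\bar\mu\ge p(\mu_w+\mu_z)$. We use $\mathrm{KL}\le\chi^2$, the fact that a mean minimises mean square deviation, and part (a):
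$$\sum_wP(z,w)\,\mathrm{KL}(\mu_w\|\bar\mu)\le\sum_wP(z,w)\sum_v\frac{(\mu_w(v)-\mu_z(v))^2}{\bar\mu(v)}\le\frac Cn .$$
In terms of Shannon entropy $\mathsf H$, this says that for $1\le k<t$,
$$\mathsf H(X_t\mid X_{k-1})-\mathsf H(X_t\mid X_k)\le C/(t-k).$$
Let $t\ge2$, $s=\lfloor t/2\rfloor$ and $n=t-s$. Summing over $k\le s$ gives
$$\mathsf H(X_t)-\mathsf H(X_t\mid X_s)=\sum_wP^s(x,w)\,\mathrm{KL}\big(P^n(w,\cdot)\,\|\,P^t(x,\cdot)\big)\le C.\tag{8}$$

Define $\rho(t)=\sup_x\min_z\mathbb E_xd(X_t,z)$. For each $w$, choose $z_w$ with $\mathbb E_wd(X_n,z_w)\le\rho(n)$. Lemma 7, applied to $d(\cdot,z_w)$, gives
$$\mathbb E_xd(X_t,z_w)\le\rho(n)+\sqrt{2t\,\mathrm{KL}(P^n(w,\cdot)\|P^t(x,\cdot))}.$$
By (8), this relative entropy is at most $C$ for some $w$. Hence $\rho(t)\le\rho(\lceil t/2\rceil)+C\sqrt t$. Since $\rho(1)\le1$, iteration gives $\rho(t)\le C\sqrt t$. The tail bound follows from Lemma 7. ∎

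## 6. Proof of Corollary 4

(a) If the series converges, then $\sum_th_t(x,x)\le C\sum_t1/V(x,\sqrt t)<\infty$, so the walk is transient.

The converse is classical. The edges between the spheres of radii $r$ and $r+1$ form disjoint cutsets, of conductance at most $V(x,r)-V(x,r-1)$. By Cauchy–Schwarz, the reciprocals of these conductances over $2^k\le r<2^{k+1}$ sum to at least $4^k/V(x,2^{k+1})$. Now apply the Nash-Williams criterion.

(b) Iterating (8) gives $\mathsf H(X_t)\le C\log(2t)$ for every starting point. By Jensen's inequality and (4),
$$e^{-\mathsf H(X_t)}\le\sum_zP^t(x,z)^2\le Mh_{2t}(x,x)\le C/V(x,\sqrt t).$$
This is the volume bound. Theorem 1 then gives $\mathbb P_x(d(x,X_t)\ge R)\le Ct^Ce^{-R^2/2t}$, which implies the displacement bound.

(c) In this part constants may depend on $K$. Under condition 1, the ratios $V(x,\sqrt t)/V(y,\sqrt t)$ and $V(x,d(x,y))/V(x,\sqrt t)$ are at most polynomial in $1+d(x,y)/\sqrt t$. Theorem 1 then gives $h_t(x,\cdot)\le C/V(x,\sqrt t)$, and summing it over annuli gives condition 2.

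Condition 2 implies $h_{2t}(x,x)\ge c/V(x,C\sqrt t)$, by Markov's inequality and Cauchy–Schwarz. Condition 3 implies the same bound directly. Comparing it with (4) at radius $4C\sqrt t$ gives condition 1 for large radii, and (H1) handles bounded radii. (The implication $2\Rightarrow1$ is due to Zhou [18].)

Finally assume conditions 1 and 2. Since $P$ has spectrum in $[0,1]$, we have $h_t(x,x)\ge h_{2t}(x,x)\ge c/V(x,\sqrt t)$. For $t\ge2$, apply Lemma 6 to $h_t(x,\cdot)=P^{\lfloor t/2\rfloor}h_{\lceil t/2\rceil}(x,\cdot)$:
$$|h_t(x,y)-h_t(x,x)|\le \frac{C\,d(x,y)}{\sqrt t\,V(x,\sqrt t)}.$$
Condition 3 follows. ∎

## 7. Proof of Theorem 5

We build a slightly tilted strip in which the walk has a small constant horizontal drift. Reversibility then forces the width to grow exponentially.

### 7.1 A curvature criterion

Consider a region
$$\Omega=\{(i,j)\in\mathbb Z^2:0\le i\le N,\ w_-(i)\le j\le w_+(i)\},$$
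where $w_\pm$ have increments in $\{0,1\}$ and each column has at least $12$ vertices. Join points at $\ell^\infty$-distance $1$. Clamping $j$ to $[w_-(i),w_+(i)]$ is $1$-Lipschitz, so the graph distance is the $\ell^\infty$-distance. In the coordinates $\xi=(i+j)/2$, $\zeta=(i-j)/2$, it is the $\ell^1$-distance.

We give the edges symmetric conductances and the vertices masses $m$, subject to:

> $(*)$ Vertical conductances lie in $[290,310]$ and all others in $[\frac12,11]$. Masses lie in $\{\frac12,1\}$, and equal $1$ except possibly at the top and bottom of a column.

The rate $q(z,z')$ is the conductance of $zz'$ divided by $m(z)$. Put
$$\Delta f(z)=\sum_{z'}q(z,z')(f(z')-f(z)),\qquad P=I+10^{-4}\Delta.$$
Then $P$ is reversible for $m$ and satisfies (H1) with an absolute $p$. Denote the eight rates at a vertex by arrows, with rate $0$ for a missing edge. Define
$$U=(q_\searrow,\ q_\searrow+q_\rightarrow+q_\downarrow,\ -q_\nwarrow,\ -q_\nwarrow-q_\leftarrow-q_\uparrow),$$
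$$\tilde U=(q_\nearrow,\ q_\nearrow+q_\rightarrow+q_\uparrow,\ -q_\swarrow,\ -q_\swarrow-q_\leftarrow-q_\downarrow).$$

**Lemma 9.** *Under $(*)$, condition (H2) holds if all edges $zz'$ satisfy the following.*

*(a) If $z'=z+(1,0)$, then $\Delta i(z')\le\Delta i(z)$.*

*(b) If $z'=z+(0,1)$ and neither vertex is an end of its column, then $\Delta j(z')\le\Delta j(z)$.*

*(c) If $z'=z+(1,1)$, then $\Delta\xi(z')-\Delta\xi(z)+\frac12\|U(z')-U(z)\|_1\le0$. If $z'=z+(1,-1)$, the same holds with $\zeta,\tilde U$ in place of $\xi,U$.*

*Proof.* We pair part of the jump rates at $z$ with equal rates at $z'$. All unpaired jumps are made alone. This defines a coupling for $P$, so it suffices to show that the expected rate of change of the distance is non-positive. Vertical rates are at least $290$ and all others are at most $22$, so the pairings below are possible.

*Horizontal edges.* Pair the jumps $\nearrow,\searrow$ of $z$ with $\uparrow,\downarrow$ of $z'$ respectively. Pair $\nwarrow,\swarrow$ of $z'$ with $\uparrow,\downarrow$ of $z$. After every move the distance equals the difference of the $i$-coordinates. Its rate of change is $\Delta i(z')-\Delta i(z)$.

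*Vertical edges.* If neither vertex is an end of its column, pair $\nearrow,\nwarrow$ of $z$ with $\uparrow$ of $z'$, and pair $\searrow,\swarrow$ of $z'$ with $\downarrow$ of $z$. The distance then always equals the difference of the $j$-coordinates, so (b) applies. If one vertex is an end, pair nothing. The rate of change is then at most $-2\cdot290+310+12\cdot22<0$.

*Diagonal edges.* Let $z'=z+(1,1)$. Leave $\nearrow,\swarrow$ unpaired. Pair the jumps that increase $\zeta$ in decreasing order of size, as far as possible, and do the same for the jumps that decrease $\zeta$. The absolute difference of the $\zeta$-coordinates then grows at rate $\frac12\|U(z')-U(z)\|_1$. Each paired jump changes $\xi$ by at most $1/2$, so the difference of the $\xi$-coordinates stays non-negative. The rate of change of the distance is therefore the expression in (c). The other diagonal is symmetric. ∎

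The entries of $U$ sum to $2\Delta\zeta$, those of $\tilde U$ sum to $2\Delta\xi$, and $i=\xi+\zeta$. So where $\Delta i$ is constant, (c) follows from the entrywise condition
$$U\text{ is non-decreasing along }(1,1),\qquad\tilde U\text{ is non-decreasing along }(1,-1).\tag{9}$$
Conditions (a)–(c) are invariant under the point reflection $z\mapsto-z$.

### 7.2 The interior

Let $n$ be large and put
$$\alpha=1/n,\qquad\sigma=\frac{\alpha}{9+\alpha},\qquad\beta=\alpha\sigma,\qquad\varphi(i,j)=\alpha(\sigma i-j).$$
Fix a sign $s=\pm1$. The default masses are $1$. The default conductances are as follows, with $\varphi$ evaluated at the midpoint of the edge.

| Direction | $(1,1)$ | $(1,-1)$ | horizontal | vertical |
|---|---|---|---|---|
| Conductance | $4+\alpha$ | $4$ | $1+s\varphi$ | $300-s\varphi$ |

At a vertex with eight default edges, $\Delta i=s\beta$ and $\Delta j=s\alpha$. The vectors $U,\tilde U$ there equal constants $U_0,\tilde U_0$, both of the form $(4,305,-4,-305)+O(\alpha)$.

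Our strip uses $s=+1$. Point reflection exchanges the two signs. We therefore construct an upper wall for each sign, and reflect the one for $s=-1$ to obtain the lower wall. We assume $|\varphi|\le1/3$ for now and verify this in §7.4.

### 7.3 An upper wall

Let $T_i=(i,w(i))$ be the top vertices, and let $k_i$ be the conductance of $T_iT_{i+1}$. Start with a horizontal edge of conductance $1$ and proceed to the right. Make a *step* at $i$, meaning $w(i+1)=w(i)+1$, exactly when $k_{i-1}\ge10$. Otherwise put $w(i+1)=w(i)$. Give $T_i$ mass $1$ if there is a step at $i$, and mass $1/2$ otherwise.

At a step $i$ write
$$A=T_i,\qquad B=T_{i+1},\qquad A'=A+(1,0),\qquad A''=A+(2,0).$$
Change the default conductances of $AA'$, $A'A''$, $BA'$, $BA''$ by $+6,+2,-2,-2$ respectively, and set
$$k_i=k_{i-1}-7-s\varphi(i+\tfrac12,w(i))+\alpha+s\beta,\qquad k_{i+1}=k_i-2+s\beta/2.\tag{10}$$
At all other indices set
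$$k_i=k_{i-1}+\alpha+s\beta/2.\tag{11}$$

These equations say precisely that $\Delta i=s\beta$ at every top vertex. The only other affected vertices are $A'$, which also lacks its $\nwarrow$ edge, and $A''$. The changes in $\Delta i$ there are $4-6+2=0$ and $2-2=0$. So $\Delta i=s\beta$ everywhere, and (a) holds.

At a step we have $k_{i-1}\in[10,10+2\alpha]$, $k_i\in[2.6,3.4]$ and $k_{i+1}\in[0.6,1.4]$. Hence $(*)$ holds, and consecutive steps are between $8n$ and $10n$ columns apart.

The value of $\Delta j$ is lowered by $6$ at $A'$ and by $2$ at $A''$. Both vertices lie directly below top vertices, so (b) holds.

To check (9), we list all non-default values.

| Vertex | $U$ | $\tilde U$ |
|---|---|---|
| $A'$ | $U_0+(0,2,4,0)$ | $\tilde U_0-(0,0,0,6)$ |
| $A''$ | $U_0+(0,0,2,0)$ | $\tilde U_0-(0,0,0,2)$ |
| $A$ | $(4,\ 311+O(\alpha),\ 0,\ -k_{i-1})$ | $\le(3.4,\ 11,\ -4-\alpha,\ -313)$ |
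| $B$ | $\ge(4,590,0,0)$ | $\le(0,22,-5,-590)$ |
| other top vertices | $\ge(8,590,0,-22)$ | $\le(0,22,-8,-590)$ |

In direction $(1,1)$, a line of default vertices ends in one of four ways:

- with a top vertex of the last type;
- with $A'$ followed by such a top vertex;
- with $A''$ followed by such a top vertex;
- with $A$ followed by $B$.

The table shows that $U$ is non-decreasing in each case.

In direction $(1,-1)$, a line starts with $A$, with $A'$, with a top vertex of the last type, or with $B$ followed by $A''$. It then continues through default vertices. Since the third entry of $\tilde U_0$ is $-4-\alpha$, the table shows that $\tilde U$ is non-decreasing. This proves (9), and hence (c).

### 7.4 The shape of the walls

Put $H(i)=w(i)-\sigma i$. Let $i_1<i_2<\cdots$ be the steps, and define
$$Y_l=H(i_l)+\frac{k_{i_l-1}-10}{9+\alpha}=H(i_l)+O(\alpha).$$
Sum (10) and (11) over the $\ell=i_{l+1}-i_l$ columns from one step to the next. This gives
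$$Y_{l+1}-Y_l=s\sigma\big(H(i_l)+\sigma\ell/2\big)=s\sigma(Y_l+\theta_l),\qquad 0\le\theta_l\le1 .$$
For $i_l<i\le i_{l+1}$, the value $H(i)$ lies between $H(i_{l+1})$ and $H(i_l)+1$.

For $s=+1$, start with $H(0)=20$. Then $Y_1\ge18$ and $Y_l$ grows geometrically. We stop when $H$ first reaches $n/4$, and we have $H\ge17$ throughout.

For $s=-1$, start as far to the left as needed, with $|H|\le1$. Then $|Y_l|\le3$ for all $l$, and $|H|\le5$ throughout.

These bounds justify inductively the assumption $|\varphi|\le1/3$, both on the walls and between them. Reflect the second wall to form the lower boundary. Each column then has between $12$ and $n/3$ vertices, so the modifications at the two walls do not interact.

### 7.5 The two ends

Cut the strip at one of its first $30$ columns and at one of its last $30$ columns. Choose each at distance more than $3$ from the original ends and from every step of either wall. Relabel the retained columns $0,\dots,N$. Column $0$ has at most $30$ vertices, and column $N$ has at least $n/5$.

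In column $N$, delete the edges going right, and add $4+l\alpha$ to the conductance of the $l$-th vertical edge from the bottom. At a vertex $z'$ of this column, let $g_\uparrow,g_\downarrow$ be the added rates and $q$ the old rates. Since $l\alpha\le1/3$,
$$0\le g_\uparrow\le q_\nearrow+q_\rightarrow,\qquad0\le g_\downarrow\le q_\searrow+q_\rightarrow .$$
Moreover the quantity
$$e:=g_\uparrow-g_\downarrow-q_\nearrow+q_\searrow$$
vanishes, except at the top vertex, where $e\le0$.

The modification lowers $\Delta i(z')$ and changes $\Delta j(z')$ by $e$. So (a) and (b) persist.

For an edge arriving at $z'$ in direction $(1,1)$, the left side of (c) increases by at most
$$\Big(-q_\nearrow-\frac{q_\rightarrow}2+\frac{g_\uparrow-g_\downarrow}2\Big)+\frac{q_\searrow+(q_\searrow+q_\rightarrow-g_\downarrow)+g_\uparrow}2=e\le0 .$$
For an edge arriving in direction $(1,-1)$, the symmetric bound is $-e$. This is $0$, because no such edge ends at the top vertex. So (c) persists.

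Treat column $0$ in the same way after point reflection. Condition $(*)$ still holds, and Lemma 9 gives (H2).

### 7.6 Volume and displacement

Let $M_i$ be the mass of column $i$, and let $\Phi_i$ be the total conductance between columns $i$ and $i+1$. Summing $m\,\Delta i=\beta m$ over a column gives
$$\Phi_i-\Phi_{i-1}=\beta M_i\qquad(0<i<N).$$
By $(*)$ we have $\Phi_{i-1}\asymp M_i\asymp\Phi_i$, so $\log(\Phi_i/\Phi_{i-1})\asymp\beta$. Since $M_0\asymp1$ and $M_N\asymp n$, it follows that
$$N\asymp\beta^{-1}\log n\asymp n^2\log n,\qquad M_{i+l}\ge ce^{c\beta l}M_i .$$
Let $o$ lie in column $0$. Its distance to any vertex of column $i$ is between $i$ and $i+30$. With $r=\lfloor N/2\rfloor$ and $n$ large,
$$V(o,2r)\ge ce^{c\beta(r-30)}V(o,r)\ge r^{c'}V(o,r).$$

Finally put $F=N-i$. Outside column $N$ we have $\Delta i\ge\beta$, so $\Delta(F^2)\le-2\beta F+C$ everywhere. Take $T=\lceil2\cdot10^4N/\beta\rceil$. For large $n$,
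$$\frac1T\sum_{t<T}\mathbb E_oF(X_t)\le\frac{10^4N^2/T+C}{2\beta}\le\frac N2 .$$
Thus $\mathbb E_od(o,X_t)\ge N/2$ for some $t\le T$, and necessarily $t\ge N/2$. Since $T\log T\asymp n^4\log^2n\asymp N^2$, this proves Theorem 5. ∎

## Appendix. The Bakry–Émery conjecture of [6] is false

Conjecture 1.9 in the arXiv version of [6] asserts that a $D$-regular graph of diameter $L$ has a vertex of normalised Bakry–Émery $\infty$-curvature at most $1/D+1/L$. For the unnormalised Laplacian the bound reads $1+D/L$.

Replace each vertex of the $5$-cube by a clique $K_{17}$, and join adjacent cliques completely. Then $D=101$ and $L=5$, so the conjectured bound is $21.2$. We show that the curvature is at least $21.25$ at every vertex $x$.

Write $y\simeq x$ for "equal or adjacent". If $f(x)=0$, expanding the definitions gives $2\Gamma f(x)=\sum_{y\simeq x}f(y)^2$ and
$$2\Gamma_2f(x)=\frac12\sum_{y\simeq x}\sum_{z\simeq y}(f(z)-2f(y))^2-102\sum_{y\simeq x}f(y)^2+\Big(\sum_{y\simeq x}f(y)\Big)^2.$$
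Regard the two right sides as quadratic forms $\mathcal Q_1,\mathcal Q_2$ in an arbitrary function $f$. Both split over the decomposition of $f$ into a part that is constant on cliques and a part with zero mean on each clique. On the zero-mean part, $\mathcal Q_2\ge102\,\mathcal Q_1$.

On the constant part, let $a$ be the value on the clique of $x$, and let $b_1,\dots,b_5$ be the values on the adjacent cliques. Minimise over the values at distance $2$, and then use $2ab\le\frac43a^2+\frac34b^2$:
$$\mathcal Q_2\ge17^2\Big(8a^2+2\sum b_i^2-2a\sum b_i\Big)\ge\frac54\cdot17^2\Big(a^2+\sum b_i^2\Big)=21.25\,\mathcal Q_1 .$$
Hence $\Gamma_2\ge21.25\,\Gamma$. ∎
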